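\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{rhp}{Riemann--Hilbert problem}[section]
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sr}{\mathsf r}
\newcommand{\sm}{\mathsf m}
\newcommand{\sv}{\mathsf v}
\newcommand{\db}{\bar\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Nonlinear steepest descent in every genus]{Nonlinear steepest descent in every genus: the Cauchy problem for zero-curvature equations on real algebraic curves}
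\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the inverse scattering transform and the nonlinear steepest descent method for rank two Lax pairs whose spectral parameter lies on a real dividing curve of arbitrary genus. The corresponding equations include the nonlinear Schr\"odinger and Landau--Lifshitz equations, and in general the vector bundle on the curve is one of the unknowns. We prove that every Schwartz datum has a unique global solution. We compute its large time asymptotics, solitons and radiation included, in all directions outside a compact null set. In the absence of spectral singularities the resolution into solitons is uniform on the whole line.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The inverse scattering method reduces an integrable PDE to a Riemann--Hilbert problem, and the nonlinear steepest descent method of Deift and Zhou \cite{DZ93} extracts asymptotics from that problem. Both are well understood when the Lax matrices are rational in the spectral parameter. On a curve of genus $g>0$ there is an obstruction from the start: by the Riemann--Roch theorem, the zero-curvature equation for matrices with fixed poles is overdetermined \cite{ZM83}.

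One way around it is a symmetry that makes the underlying vector bundle rigid. The main example is the Landau--Lifshitz (LL) equation, with its elliptic Lax pair \cite{Skl79} and its Riemann--Hilbert problem on a torus \cite{Mik82,Rod84}. Its soliton-free asymptotics were derived in \cite{BI88}. They were proved by Desiraju, Its and Prokhorov \cite{DIP24}, who extended steepest descent to this problem as a case study for integrable systems on curves.

The other way works in every genus. Krichever and Novikov \cite{KN80} let the bundle move with $x$ and $t$. Krichever \cite{Kri02} and Levin, Olshanetsky and Zotov \cite{LOZ03} identified the resulting equations as field analogues of Hitchin systems, and related models arise from four-dimensional gauge theory \cite{CY19}. This theory is algebraic and Hamiltonian. To our knowledge, there has been no inverse scattering transform on the line and no large time analysis for these equations when $g\ge2$. There are two difficulties. The usual coordinates on the moduli space of bundles, and the Cauchy kernels built from them, degenerate on a divisor. Moreover the bundle is an unknown, and we shall see that it does not return to its unperturbed position as $t\to\infty$.

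In this paper we solve the Cauchy problem for a compact real form of the rank two equations, in every genus. We describe the bundle by unitary monodromy on one half of a real curve. The inverse problem then becomes a Dirichlet problem for a flat Hermitian metric, which is always solvable by a theorem of Donaldson \cite{Don92}. The singular integral equation is replaced by a variational formula in which the monodromy is allowed to move.

We use several ideas from elsewhere. Twisted Poincar\'e series appear in \cite{Ber88}, and our variational argument is modelled on \cite{AB60}. The $\db$ form of steepest descent follows \cite{DMM19,BJM18}. Spectral singularities in genus zero were first handled by Zhou \cite{Zho89}. Steepest descent on Riemann surfaces has also been developed for orthogonal polynomials on elliptic curves \cite{Ber22}, and for finite-gap backgrounds of equations with rational Lax pairs. In the latter setting Kamvissis and Teschl \cite{KT12} found a drift on the Jacobian analogous to \eqref{drift} below.

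We now describe the equations. Let $X$ be a real curve of genus $g\ge0$ which is divided by its real points into two halves, and let $\cR$ be one closed half. Thus $\cR$ is an arbitrary compact bordered Riemann surface and $X$ is its double. Write
\[
X=\Omega/\cG,\qquad \cR=(\HH\cup\Sigma)/\cG,\qquad \Sigma=\Omega\cap(\RR\cup\{\infty\}).
\]
Here $\HH$ is the upper half-plane, $\cG\subset PSL_2(\RR)$ is a Fuchsian Schottky group with free generators $\gamma_1,\dots,\gamma_g$, and $\Omega$ is its domain of discontinuity. Fix pairwise inequivalent \emph{marked points} $p_1=\infty,p_2,\dots,p_N\in\Sigma$. Put $\zeta_1=z$ and $\zeta_j=h_j/(p_j-z)$ for $j\ge2$, with constants $h_j>0$.

For a representation $\rho:\cG\to SU(2)$, let $\cL_\rho$ be the space of traceless $2\times2$ matrix functions $W$ with the following properties. They are meromorphic in $\Omega$, with poles only on the orbits of the marked points. They are anti-Hermitian on $\Sigma$. For every $\gamma\in\cG$ the matrix
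\[
C_\gamma(W)=W\circ\gamma-\rho(\gamma)W\rho(\gamma)^{-1}
\]
is independent of $z$. The polar parts $f_j(\zeta_j)$ of $W$ at $p_j$ and its constant term $W_0$ at $\infty$ can be prescribed freely, with coefficients in $\mathfrak{su}(2)$. They determine $W$ (appendix \ref{app:series}):
\begin{equation}\label{series}
W(z)=W_0+f_1(z)+\sum_{(j,\gamma)\ne(1,e)}\rho(\gamma)^{-1}\big[f_j(\zeta_j(\gamma z))-f_j(\zeta_j(\gamma\infty))\big]\rho(\gamma).
\end{equation}

The unknown is $u=(q,S_2,\dots,S_N,\rho)$, a function of $(x,t)$. Here $q$ is complex, the spins $S_j$ are traceless Hermitian matrices with $S_j^2=I$, and $\rho$ is a representation as above. Set
\[
S_1=\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
\]
Fix real numbers $\alpha_j,\beta_j$, and exclude the trivial case in which all $\alpha_j$ vanish and all $\beta_j$ coincide. The Lax matrices $U,V\in\cL_\rho$ are defined by their expansions at the marked points,
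\begin{align}
U&=-\ii\zeta_jS_j+A_j+\ii J_j\zeta_j^{-1}+\dots,& A_1&=Q,\label{U}\\
V&=-\ii(\alpha_j\zeta_j^2+\beta_j\zeta_j)S_j+\tfrac{\alpha_j}2\zeta_jS_j\nabla_jS_j+B_j+\dots,& \nabla_j&=\partial_x-[A_j,\,\cdot\,],\label{V}
\end{align}
where $B_1=\frac{\ii\alpha_1}{2}\sigma_3(Q_x+|q|^2)+\ii\alpha_1J_1^{\rm off}+\beta_1Q$ and ``off'' denotes the off-diagonal part. The remaining coefficients, among them $J_j$, are determined by \eqref{series}. The system we study is
\begin{equation}\label{system}
U_t-V_x+[U,V]=0,\qquad \rho(\gamma)_x=C_\gamma(U)\rho(\gamma),\qquad \rho(\gamma)_t=C_\gamma(V)\rho(\gamma).
\end{equation}
The second equation is a constraint on the Cauchy data. Given the last two equations, the curvature belongs to $\cL_\rho$, so it vanishes if and only if its polar parts and its constant term do. The polar parts give
\begin{equation}\label{spin}
\partial_tS_j-[B_j,S_j]=\tfrac{\ii\alpha_j}{4}\big[S_j,\nabla_j^2S_j+4J_j\big]+\beta_j\nabla_jS_j .
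\end{equation}
These are LL equations whose anisotropy $J_j$ depends on the moving bundle. For $j=1$ the equation holds by the choice of $B_1$. The constant term gives an equation $\ii q_t+\frac{\alpha_1}2q_{xx}+\alpha_1|q|^2q=\cdots$, where the omitted terms are of order at most one.

\begin{remark}
For $g=0$, $N=1$, $\alpha_1=2$, $\beta_1=0$, the system is the focusing nonlinear Schr\"odinger equation. For the LL equation, in the notation of \cite{DIP24}, take the annulus $\cR=\{-2K'\le\Im\lambda\le0\}/2K\mathbb Z$ with marked points $0$ and $-2\ii K'$. The LL Lax matrices lie in $\cL_\rho$ with constant monodromy $\ii\sigma_3$ and spins $\mathbf L=\sum L_m\sigma_m$ and $-\sigma_1\mathbf L\sigma_1$. After a unitary gauge transformation they take the form \eqref{U}, \eqref{V}. So the equation of \cite{DIP24} is a reduction of the case $g=1$, $N=2$.
\end{remark}

Let $k$ and $\omega$ be the scalar series \eqref{series} with $W_0=0$, without $\rho$, and with $f_j=\zeta_j$ and $f_j=\alpha_j\zeta_j^2+\beta_j\zeta_j$ respectively. They are Abelian integrals with real periods $k_\gamma=k\circ\gamma-k$ and $\omega_\gamma=\omega\circ\gamma-\omega$. Each term of $k$ is a M\"obius map of $\HH$, so $\Im k>0$ in $\HH$ and $k'>0$ on $\Sigma$. For a character $\chi:\cG\to U(1)$ put
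\[
\theta=xk+t\omega,\qquad \chi^{x,t}(\gamma)=\chi(\gamma)\ee^{-\ii(xk_\gamma+t\omega_\gamma)}.
\]
The \emph{vacuum} solutions are $q=0$, $S_j=\sigma_3$, $\rho=(\chi^{x,t})^{\sigma_3}$. A \emph{Schwartz datum} is a smooth function $u(x)$ which satisfies the constraint and for which $q$, $S_j-\sigma_3$ and $\rho(\gamma_i)_{12}$ are Schwartz functions. A \emph{Schwartz solution} is a smooth solution for which these functions are smooth in $t$ with values in the Schwartz space.

In section \ref{sec:direct} we attach to each Schwartz datum a character $\chi$, describing the vacuum at $x=+\infty$, a holomorphic transition coefficient $a$ in $\HH$, and a reflection coefficient $r$ on $\Sigma$. At each zero $z_l\in\HH$ of $a$ we also obtain a principal part $c_l$, which for a simple zero amounts to the norming constant. Zeros of $a$ on $\Sigma$ are called \emph{spectral singularities}. We call a function \emph{flat} on a set if it vanishes there to infinite order.

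\begin{theorem}\label{thm:ist}
The map $u\mapsto(\chi,r,c)$ is a bijection from the Schwartz data without spectral singularities onto the triples with the following properties.
\begin{enumerate}
\item $\chi$ is a character of $\cG$.
\item $r\in C^\infty(\Sigma)$ is flat at the marked points, and $r\circ\gamma=\chi(\gamma)^{-2}r$.
\item $c=(c_l)$ is a family of nonzero principal parts at the points of finitely many orbits in $\HH$, and $c\circ\gamma=\chi(\gamma)^{-2}c$ modulo holomorphic functions.
\end{enumerate}
\end{theorem}

The next two theorems make no spectral assumption on the datum.

\begin{theorem}\label{thm:cauchy}
For every Schwartz datum, the system \eqref{system} has a unique Schwartz solution, and this solution exists for all $t\in\RR$.
\end{theorem}

To state the asymptotics, introduce the \emph{velocity} $\sv=-\Im\omega/\Im k$. It is a smooth function on $\cR$ away from the marked points. On $\partial\cR$ it equals the nonconstant meromorphic function $-d\omega/dk$. Let $\cV_{\rm cr}$ be the finite set consisting of the critical values of $\sv|_{\partial\cR}$ and its finite limits at the marked points. Let $\cV_{\rm sing}$ be the set of velocities of the spectral singularities. It is compact and has Lebesgue measure zero.

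The function $a$ has the canonical factorization
\begin{equation}\label{canon}
a(z)=\prod_l\frac{z-z_l}{z-\bar z_l}\;\exp\Big(\frac{\ii}{\pi}\int_\Sigma\frac{d\lambda(s)}{s-z}\Big).
\end{equation}
Zeros are repeated according to multiplicity, and $d\lambda$ is the sum of $-\log|a|\,ds$ and a positive singular measure carried by the spectral singularities. Fix a closed interval $\cV\subset\RR\setminus\cV_{\rm sing}$, possibly unbounded. For $v=x/t\in\cV$ put
\begin{equation}\label{aminus}
a_-(z)=\prod_{\sv(z_l)>\sup\cV}\frac{z-z_l}{z-\bar z_l}\;\exp\Big(\frac{\ii}{\pi}\int_{\sv(s)>v}\frac{d\lambda(s)}{s-z}\Big).
\end{equation}
Only finitely many orbits of zeros have velocity in $\cV$. Let $\hat u$ be the value at $(x,t)$ of the reflectionless solution with scattering data
\begin{equation}\label{hatdata}
\hat\chi(\gamma)=\frac{\chi(\gamma)}{a_-(\gamma\infty)},\qquad \hat r=0,\qquad \hat c_l=\text{principal part of }a_-^2c_l\quad\text{for }\sv(z_l)\in\cV .
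\end{equation}
Let $\hat Y(z)$ be its wave matrix, defined in \eqref{Y}. If $\cV$ contains no $\sv(z_l)$, then $\hat u$ is a vacuum and $\hat Y=I$.

\begin{theorem}\label{thm:asymp}
Let $u$ be the solution with an arbitrary Schwartz datum, and let $t\to+\infty$.
\begin{enumerate}
\item The differences $q-\hat q$, $S_j-\hat S_j$ and $\rho(\gamma_i)-\hat\rho(\gamma_i)$ tend to zero uniformly for $x/t\in\cV$. Without spectral singularities one may take $\cV=\RR$.
\item If $\cV$ is compact and disjoint from $\cV_{\rm cr}$, then for every $\varepsilon>0$, uniformly for $x/t\in\cV$,
\begin{align*}
q&=\hat q+2\ii\sum_s(\mathsf A_s)_{12}+O(t^{-1+\varepsilon}),\\
S_j&=\hat S_j+\sum_s\frac{[\mathsf A_s,\hat S_j]}{p_j-s}+O(t^{-1+\varepsilon}),\qquad j\ge2,\\
\rho(\gamma_i)&=\hat\rho(\gamma_i)+\sum_s\frac{\mathsf A_s\,\hat\rho(\gamma_i)}{\gamma_i\infty-s}+O(t^{-1+\varepsilon}).
\end{align*}
The sums run over all stationary points $s\in\Sigma$ of $\vartheta=vk+\omega$ and converge absolutely. With $\varsigma=\operatorname{sgn}\vartheta''(s)$ and $\nu=\frac1{2\pi}\log(1+|r(s)|^2)$,
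\begin{gather*}
\mathsf A_s=\varsigma\sqrt{\frac{\nu}{2t|\vartheta''(s)|}}\;\hat Y(s)\begin{pmatrix}0&\ee^{\ii\varphi_s}\\-\ee^{-\ii\varphi_s}&0\end{pmatrix}\hat Y(s)^{-1},\\
\varphi_s=-2t\vartheta(s)+\varsigma\nu\log\big(2t|\vartheta''(s)|\big)-\varsigma\Big(\frac\pi4+\arg\Gamma(\ii\nu)\Big)-\arg r(s)-2\arg\mathsf a_s,\\
\mathsf a_s=\lim_{z\to s}a_-(z)\big(\varsigma(z-s)\big)^{-\ii\varsigma\nu}.
\end{gather*}
The power is the principal one, and $\mathsf A_s=0$ if $r(s)=0$.
\end{enumerate}
\end{theorem}

Thus the radiation is a Poincar\'e series of Zakharov--Manakov waves. It also has an effect of order one on the bundle. If $a$ has no zeros, the vacuum seen along the ray $x=vt$ has the character
\begin{equation}\label{drift}
\hat\chi(\gamma)=\chi(\gamma)\exp\Big(\frac1{2\pi\ii}\int_{\sv(s)>v}\frac{\log(1+|r(s)|^2)}{s-\gamma\infty}\,ds\Big),\qquad\gamma\ne e.
\end{equation}
After summation over $\cG$, the kernel becomes a holomorphic differential on $X$, so this is a drift on the Jacobian. We make no claim about directions in $\cV_{\rm sing}$, and on $\cV_{\rm cr}$ we obtain only the leading term.

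Section \ref{sec:direct} treats the direct problem. In section \ref{sec:inverse} we solve the inverse problem and prove Theorem \ref{thm:ist}, and in section \ref{sec:time} we prove Theorem \ref{thm:cauchy}. Section \ref{sec:nsd} contains the parametrices and the small norm theory, and section \ref{sec:proof} the proof of Theorem \ref{thm:asymp}. The appendices collect the facts we need about Poincar\'e series and the parabolic cylinder model.

\section{Direct scattering problem}\label{sec:direct}

We write $|\cdot|$ for the operator norm, $E_{12},E_{21}$ for the matrix units, and $|\gamma|$ for word length. Let $\Sigma'$ be $\Sigma$ without the orbits of the marked points. Let $y$ be a smooth boundary defining function on $\cR$, so that $\Im k\ge cy$ for some $c>0$. Fix a Schwartz datum.

\begin{proposition}\label{prop:schwartz}
The matrix $U+\ii k\sigma_3$ is a Schwartz function of $x$, locally uniformly in $z$ and with Schwartz polar parts. There are characters $\chi_\pm$ such that $\rho(\gamma)\ee^{\ii xk_\gamma\sigma_3}\to\chi_\pm(\gamma)^{\sigma_3}$ as $x\to\pm\infty$.
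\end{proposition}
\begin{proof}
Suppose the derivatives of the $\rho(\gamma_i)$ up to order $n$ are bounded. By unitarity, those of $\rho(\gamma)$ are $O(|\gamma|^n)$. By \eqref{series} and \eqref{burnside}, those of $U$ and $C_{\gamma_i}(U)$ are bounded. The constraint then bounds the derivatives of order $n+1$. So all derivatives are bounded.

Expanding the commutator $[\rho(\gamma),\sigma_3]$ along the word $\gamma$, we see that the Schwartz seminorms of $\rho(\gamma)^{-1}S_j\rho(\gamma)-\sigma_3$ grow polynomially in $|\gamma|$. The first claim follows from \eqref{series} and \eqref{burnside}. It shows that $C_\gamma(U)+\ii k_\gamma\sigma_3$ is Schwartz, and the constraint gives the second claim.
\end{proof}

For $z\in\Sigma'$ the equation $\Psi_x=U\Psi$ has $SU(2)$-valued Jost solutions $\Psi_\pm=M_\pm\ee^{-\ii kx\sigma_3}$, where
\begin{equation}\label{volterra}
M_\pm(x)=I+\int_{\pm\infty}^x\ee^{-\ii k(x-x')\sigma_3}\big(U+\ii k\sigma_3\big)(x')M_\pm(x')\ee^{\ii k(x-x')\sigma_3}dx'.
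\end{equation}
Since $\Im k>0$, iteration shows that the columns $M_-^{(1)}$ and $M_+^{(2)}$ extend holomorphically to $\HH$. They are smooth up to $\Sigma'$ and vanish nowhere. Define $a,b,r$ by
\begin{equation}\label{ab}
\Psi_-=\Psi_+\begin{pmatrix}a&-\bar b\\ b&\bar a\end{pmatrix},\qquad r=\frac ba .
\end{equation}
Then $a=\det(M_-^{(1)},M_+^{(2)})$ extends to $\HH$. The constraint says that $\rho(\gamma)^{-1}\Psi\circ\gamma$ solves the equation whenever $\Psi$ does. Hence
\begin{equation}\label{auto}
\Psi_\pm\circ\gamma=\rho(\gamma)\Psi_\pm\chi_\pm(\gamma)^{-\sigma_3},\qquad a\circ\gamma=\frac{\chi_+(\gamma)}{\chi_-(\gamma)}\,a,\qquad r\circ\gamma=\chi_+(\gamma)^{-2}r.
\end{equation}
We put $\chi=\chi_+$.

\begin{proposition}\label{prop:marked}
The columns $M_-^{(1)},M_+^{(2)}$ are continuous at the marked points, and at $\infty$ they form the identity matrix. The functions $a$ and $b$ are smooth on $\Sigma$, and $b$ is flat at the marked points. In particular $|a(p_j)|=1$, $a(\infty)=1$, and $|a|\le1$ in $\HH$.
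\end{proposition}
\begin{proof}
Near $p_j$ use $1/k$ as a coordinate. Then $U=-\ii kS_j+W$, where $W$ is analytic in $1/k$ and Schwartz in $x$. Choose $T_0(x)\in SU(2)$ with $T_0\sigma_3T_0^{-1}=S_j$, $T_0(-\infty)=I$ and $T_0'$ Schwartz. The gauge transformation by $T_0$ turns $U$ into $-\ii k\sigma_3+\sum_{m\ge0}W_mk^{-m}$. Multiplying $T_0$ by a diagonal unitary factor, we make $W_0$ off-diagonal. For $j=1$ we have $T_0=I$.

Put $\tau_0=I$ and solve recursively
\[
\tau_m'=-\ii[\sigma_3,\tau_{m+1}]+\sum_{l\le m}W_{m-l}\tau_l,\qquad \tau_m(-\infty)=0\quad(m\ge1).
\]
The off-diagonal parts are found algebraically and are Schwartz. The diagonal parts are primitives of Schwartz functions. For large $k$, the gauge transformation by $T=T_0\sum_{m\le n}\tau_mk^{-m}$ turns $U$ into $-\ii k\sigma_3+k^{-n}\widetilde W$. Here $\widetilde W$ and its $k$-derivatives are Schwartz uniformly in $k$, and $T(+\infty)$ is diagonal.

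By \eqref{volterra}, the analytic Jost columns of the new system differ from the coordinate vectors by $O(k^{-n})$ for $\Im k\ge0$. Its scattering matrix is $I+O(k^{-n})$ together with all real $k$-derivatives, since differentiation only inserts powers of $x$ and $x'$. Returning to the original gauge multiplies the scattering matrix by $T(+\infty)$. As $n$ is arbitrary, the claims follow. The bound $|a|\le1$ is the maximum principle on $\cR$.
\end{proof}

Let $\psi_1,\psi_2$ be the values of $M_-^{(1)},M_+^{(2)}$ at $x=0$, and put $\Psi_0=(\psi_1/a,\psi_2)$. At a zero $z_l\in\HH$ of $a$, let $c_l$ be the principal part for which $\psi_1/a-c_l\psi_2$ is holomorphic. It exists because $\psi_2\neq0$ and $\det\Psi_0=1$. Its order is the multiplicity of the zero, because $\psi_1\ne0$.

To handle all zeros of $a$ at once, we extend the reflection coefficients into $\cR$. An \emph{almost analytic} extension of a smooth function on $\Sigma$ is a smooth extension whose $\db$-derivative is flat on $\Sigma$. By Borel's lemma such extensions exist, also for sections of flat bundles, and any two differ by a function flat on $\Sigma$.

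The \emph{cusp} at $p_j$ is the part of a small neighborhood of $p_j$ where $|k|\Im k\le1$. Both $\Im k$ and $\Im\omega$ are bounded there. A function flat at $p_j$ has an almost analytic extension supported, near $p_j$, in the cusp. Indeed, a cutoff function of $|k|\Im k$ has derivatives of power growth, and it varies only where $y\ge c|k|^{-3}$.

We call $(\chi_\pm,a,\sr_\pm)$ \emph{extended scattering data} if the following hold.
\begin{enumerate}
\item[(E1)] The function $a$ is holomorphic in $\HH$, continuous up to $\Sigma$ and nonzero at the marked points. It transforms as in \eqref{auto}, and $a(\infty)=1$.
\item[(E2)] The functions $\sr_\pm$ are smooth on $\HH\cup\Sigma$ off the zeros of $a$, and $\sr_\pm\circ\gamma=\chi_\pm(\gamma)^{\mp2}\sr_\pm$. Near the marked points they are supported in the cusps, and they are flat at those points. The derivatives $\sm_\pm=\db\sr_\pm$, computed off the zeros of $a$, extend smoothly across these zeros and are flat on $\Sigma$.
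\item[(E3)] The matrix $\Theta=(I+\sr_+E_{21})a^{\sigma_3}(I-\sr_-E_{12})$ extends continuously across the zeros of $a$ and is unitary on $\Sigma$.
\end{enumerate}

\begin{proposition}\label{prop:extend}
Every Schwartz datum has extended scattering data with $\sr_+=r$ and $\sr_-=\bar b/a$ on $\Sigma$, such that
\begin{equation}\label{factor}
\Psi_0=\widetilde\Psi_+(I+\sr_+E_{21})=\widetilde\Psi_-(I+\sr_-E_{12})a^{-\sigma_3}.
\end{equation}
Here $\widetilde\Psi_\pm$ are unimodular, smooth on $\HH\cup\Sigma'$, equal to $\Psi_\pm|_{x=0}$ on $\Sigma'$, and transform as in \eqref{auto}.
\end{proposition}
\begin{proof}
We seek $\widetilde\Psi_+=(f,\psi_2)$, where $f$ is an equivariant almost analytic extension of $\Psi_+^{(1)}|_{x=0}$ with $\det(f,\psi_2)=1$. These conditions are preserved by partitions of unity on $\cR$, so we may work locally.

Near a marked point take $f=\psi_1/a-\tilde r\psi_2$, where $\tilde r$ is an almost analytic extension of $r$ supported in the cusp. Near any other boundary point take any almost analytic extension $\tilde f$ and divide it by $\det(\tilde f,\psi_2)$. In the interior take the vector orthogonal to $\psi_2$ with the required determinant.

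The first equality in \eqref{factor} now defines $\sr_+$. Differentiating it gives $\db f=-\sm_+\psi_2$, so $\sm_+$ is smooth and flat on $\Sigma$. The matrix $\widetilde\Psi_-$, with first column $\psi_1$, is built in the same way. Finally $\Theta=\widetilde\Psi_+^{-1}\widetilde\Psi_-$, which gives (E3).
\end{proof}

\section{Inverse scattering problem}\label{sec:inverse}

\subsection{Riemann--Hilbert problem with free monodromy}
Let $\rho_0:\cG\to SU(2)$ be a representation. A \emph{$\rho_0$-form} is a traceless matrix form $\mu\,d\bar z$ on $\HH\cup\Sigma$ with $\gamma^*(\mu\,d\bar z)=\rho_0(\gamma)\,\mu\,d\bar z\,\rho_0(\gamma)^{-1}$.

\begin{rhp}\label{rhp}
Given $\rho_0$ and a $\rho_0$-form $\mu$, find a continuous function $F:\HH\cup\Sigma\to SL_2(\mathbb C)$ and a representation $\rho:\cG\to SU(2)$ such that
\begin{enumerate}
\item $\db F=-F\mu$ in $\HH$;
\item $F$ is unitary on $\Sigma$;
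\item $F\circ\gamma=\rho(\gamma)F\rho_0(\gamma)^{-1}$ for all $\gamma\in\cG$;
\item $F(\infty)=I$.
\end{enumerate}
\end{rhp}

The reflections $F(\bar z)=(F(z)^*)^{-1}$ and $\mu(\bar z)=-\mu(z)^*$ extend the problem to $\Omega$, that is, to the closed curve $X$.

\begin{proposition}\label{prop:solve}
The problem has at most one solution, even among bounded functions that are allowed to be discontinuous on finitely many orbits in $\Sigma'$. If $\mu$ is smooth up to $\Sigma$, a solution exists and is smooth. It depends smoothly on $(\rho_0,\mu)$, in H\"older norms of any order on compact sets.
\end{proposition}
\begin{proof}
The ratio of two solutions is a bounded holomorphic unimodular matrix with unitary boundary values almost everywhere. Its norm is at most one by the maximum principle. So it is unitary, hence constant, hence $I$.

For existence we use Donaldson's theorem \cite[Theorem 1]{Don92}, which on a surface reads as follows. \emph{A holomorphic vector bundle over a compact Riemann surface with nonempty boundary carries a unique flat Hermitian metric, smooth up to the boundary, with prescribed smooth boundary values.} Apply it to the bundle over $\cR$ defined by $\rho_0$, with holomorphic structure $\db-\mu$ and boundary metric $I$. Call the flat metric $H$.

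On the simply connected cover choose a parallel orthonormal frame, equal to $I$ at $\infty$, and denote it by $F^{-1}$. It is holomorphic for $\db-\mu$, which is condition (1). We have $H=F^*F$, which gives (2). A deck transformation maps the frame to another parallel orthonormal frame, which gives (3) with $\rho$ unitary. The function $\log|\det F|$ is harmonic on $\cR$ and zero on $\partial\cR$. Hence $\det F=1$ and $\det\rho=1$.

For the dependence on parameters, identify smoothly the bundles of nearby representations. The linearization of the flatness equation at a solution is the Dirichlet Laplacian of a unitary connection on Hermitian endomorphisms. It is an isomorphism between H\"older spaces, so the implicit function theorem applies to $H$. The frame is obtained from $H$ by parallel transport.
\end{proof}

\subsection{Reconstruction of the linear equation}
Fix extended scattering data and $(x,t)\in\RR^2$. Let $F_\pm$ solve Riemann--Hilbert problem \ref{rhp} with $\rho_0=(\chi_\pm^{x,t})^{\sigma_3}$ and
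\begin{equation}\label{mupm}
\mu_+=\sm_+\ee^{2\ii\theta}E_{21},\qquad \mu_-=\sm_-\ee^{-2\ii\theta}E_{12}.
\end{equation}
By (E2) these forms are smooth in $(z,x,t)$, and hence so are $F_\pm$. By (E1)--(E3), the matrix $F_+\ee^{-\ii\theta\sigma_3}\Theta\ee^{\ii\theta\sigma_3}$ solves the problem for $F_-$. So it equals $F_-$, and the two problems have the same $\rho$. We may therefore define the \emph{wave matrix}
\begin{equation}\label{Y}
Y=F_+\big(I+\sr_+\ee^{2\ii\theta}E_{21}\big)=F_-\big(I+\sr_-\ee^{-2\ii\theta}E_{12}\big)a^{-\sigma_3}.
\end{equation}
It is holomorphic off the zeros of $a$. On $\Sigma$, with $r=\sr_+$, it satisfies
\begin{equation}\label{jump}
Y^*Y=\begin{pmatrix}1+|r|^2&\bar r\ee^{-2\ii\theta}\\ r\ee^{2\ii\theta}&1\end{pmatrix}.
\end{equation}
After reflection this is the familiar jump condition, as in \cite{DIP24}. Define $u$ by
\begin{equation}\label{recon}
q=2\ii\lim_{z\to\ii\infty}zY_{12},\qquad S_j=Y(p_j)\sigma_3Y(p_j)^{-1},\qquad \rho(\gamma)=Y(\gamma\infty)\chi_+^{x,t}(\gamma)^{\sigma_3}.
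\end{equation}
The last formula gives the monodromy of $F_\pm$. The first two are unchanged if $Y$ is replaced by $F_+$ or $F_-$.

\begin{proposition}\label{prop:U}
The matrix $\Psi=F_+\ee^{-\ii\theta\sigma_3}$ satisfies $\Psi_x=U\Psi$, where $U$ is the Lax matrix \eqref{U} of $u$. The constraint in \eqref{system} holds.
\end{proposition}
\begin{proof}
We have $\db\Psi=-\Psi\sm_+E_{21}$ and $\Psi\circ\gamma=\rho(\gamma)\Psi\chi_+(\gamma)^{-\sigma_3}$, where $\sm_+$ and $\chi_+$ do not depend on $x$ or $t$. Also $\Psi$ is unitary on $\Sigma'$. Hence
\[
U:=\Psi_x\Psi^{-1}=(F_+)_xF_+^{-1}-\ii kF_+\sigma_3F_+^{-1}
\]
is holomorphic in $\HH$ and anti-Hermitian on $\Sigma'$, and $C_\gamma(U)=\rho(\gamma)_x\rho(\gamma)^{-1}$. By reflection $U\in\cL_\rho$.

Since $\mu_+$ is flat at $p_j$, the Taylor series of $F_+$ there is a series in $1/\zeta_j$. So the polar part of $U$ is $-\ii\zeta_jS_j$. At infinity $F_+=I+F_1/z+\dots$ and $k=z+O(1/z)$, so the constant term is $\ii[\sigma_3,F_1]=Q$.
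\end{proof}

\begin{proposition}\label{prop:decay}
As $x\to\pm\infty$, the matrix $F_\pm-I$ and all its derivatives in $z,x,t$ are $O(|x|^{-n})$ for every $n$, locally uniformly in $z$ and $t$. Hence $q$, $S_j-\sigma_3$ and $\rho(\gamma_i)_{12}$ are smooth in $t$ with values in the Schwartz space.
\end{proposition}
\begin{proof}
On the support of $\sm_\pm$ we have $|\ee^{\pm2\ii\theta}|\le C\ee^{-c|x|y}$ for $\pm x>0$ and bounded $t$. Differentiation produces powers of $x$ and $1/y$, while $\sm_\pm$ is flat on $\Sigma$. So $\mu_\pm$ decays rapidly with all derivatives.

The solution map of Proposition \ref{prop:solve} is smooth and gives $F=I$ when $\mu=0$. The character $\chi_\pm^{x,t}$ stays in a compact torus and has bounded derivatives. The chain rule gives the first claim. The second follows from \eqref{recon}, using $F_+$ at $+\infty$ and $F_-$ at $-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ist}]
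By section \ref{sec:direct}, the scattering data have properties (1)--(3). Indeed, zeros of $a$ can accumulate in $\cR$ only at spectral singularities.

Suppose two data have the same triple, and form the matrix $(M_-^{(1)}/a,M_+^{(2)})$ for each. Both matrices satisfy \eqref{jump} with $t=0$. Both become holomorphic at $z_l$ after right multiplication by $I-c_l\ee^{2\ii kx}E_{21}$. Their ratio solves Riemann--Hilbert problem \ref{rhp} with $\mu=0$, so it is $I$. Thus $U$ and $\rho$ agree, and the map is injective.

Now let a triple be given. Define $a$ by \eqref{canon}, with $d\lambda=\frac12\log(1+|r|^2)ds$ and with zeros of the same orders as the $c_l$. It is smooth up to $\Sigma$. Its modulus is $\cG$-invariant, so $a\circ\gamma=a(\gamma\infty)a$. Put $\chi_+=\chi$, $\chi_-(\gamma)=\chi(\gamma)/a(\gamma\infty)$ and $b=ra$.

Near $\Sigma$, let $\sr_+$ and $\sr_-$ be almost analytic extensions of $r$ and $\bar b/a$, supported in the cusps near the marked points. Near one point $z_l$ of each orbit put $\sr_+=c_l$ and $\sr_-=1/(a^2c_l)$. Cut these functions off and extend them equivariantly. Then (E1) and (E2) hold. So does (E3), because
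\[
\Theta=\begin{pmatrix}a&-\bar b\\ b&\bar a\end{pmatrix}\ \text{ on }\Sigma,\qquad
\Theta=\begin{pmatrix}a&-1/(ac_l)\\ ac_l&0\end{pmatrix}\ \text{ near }z_l .
\]
By Propositions \ref{prop:U} and \ref{prop:decay}, formula \eqref{recon} at $t=0$ gives a Schwartz datum. Its Jost matrices on $\Sigma'$ are $M_\pm=F_\pm$. The columns $F_-^{(1)}$ and $F_+^{(2)}$ are holomorphic, so they are its Jost columns in $\HH$ too. By \eqref{Y}, its scattering data are the given ones.
\end{proof}

\section{Turning on time}\label{sec:time}

\begin{proposition}\label{prop:V}
For any extended scattering data, \eqref{recon} defines a Schwartz solution of \eqref{system} on $\RR^2$.
\end{proposition}
\begin{proof}
Put $R=F_+\sigma_3F_+^{-1}=\Psi\sigma_3\Psi^{-1}$. As in Proposition \ref{prop:U}, the matrix
\[
V:=\Psi_t\Psi^{-1}=(F_+)_tF_+^{-1}-\ii\omega R
\]
belongs to $\cL_\rho$, and $C_\gamma(V)=\rho(\gamma)_t\rho(\gamma)^{-1}$. The curvature of $(U,V)$ vanishes. It remains to check \eqref{V}.

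Expand $R=S_j+R_1/\zeta_j+R_2/\zeta_j^2+\dots$ at $p_j$. The identities $R^2=I$ and $R_x=[U,R]$ give $S_jR_1=-R_1S_j$ and $\nabla_jS_j=-\ii[S_j,R_1]$. Thus $R_1=\frac\ii2S_j\nabla_jS_j$, which yields the polar part in \eqref{V}.

At infinity $R_1=\ii Q$, and $R^2=I$ shows that the diagonal part of $R_2$ is $-\frac12|q|^2\sigma_3$. So the constant term $-\ii\alpha_1R_2-\ii\beta_1R_1$ of $V$ has the same diagonal part as $B_1$. Its off-diagonal part is determined by \eqref{spin} for $j=1$, which holds because the curvature vanishes. The decay is Proposition \ref{prop:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cauchy}]
Take the extended scattering data of Proposition \ref{prop:extend}. Suppose $u$ is a Schwartz solution with the given datum on a time interval containing $0$. Let $\Phi(z;x,t)$ solve $\Phi_x=U\Phi$ and $\Phi_t=V\Phi$, with $\Phi(z;0,0)=I$. It is holomorphic in $\HH$, unitary on $\Sigma'$, and
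\[
\Phi\circ\gamma=\rho(\gamma;x,t)\,\Phi\,\rho(\gamma;0,0)^{-1}.
\]
For $z\in\Sigma'$ put $N_\pm=\Phi\widetilde\Psi_\pm\ee^{\ii\theta\sigma_3}$. At $t=0$ this is $M_\pm$, and
\[
\partial_tN_\pm=(V+\ii\omega\sigma_3)N_\pm-\ii\omega[\sigma_3,N_\pm].
\]
As in Proposition \ref{prop:schwartz}, $V+\ii\omega\sigma_3\to0$ as $|x|\to\infty$, locally uniformly in $t$. Hence $N_\pm\to I$ as $x\to\pm\infty$ for each $t$. So $N_\pm$ are the Jost matrices at time $t$.

By analytic continuation, $\Phi\Psi_0\ee^{\ii\theta\sigma_3}$ is the matrix $(M_-^{(1)}/a,M_+^{(2)})$ at time $t$. By Proposition \ref{prop:marked} it is continuous at the marked points and equals $I$ at $\infty$. In view of \eqref{factor}, the matrix $\Phi\widetilde\Psi_+\ee^{\ii\theta\sigma_3}$ solves the problem that defines $F_+$. Therefore
\begin{equation}\label{YPhi}
Y=\Phi\Psi_0\ee^{\ii\theta\sigma_3},
\end{equation}
and $u$ is given by \eqref{recon}. This proves uniqueness.

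The same argument at $t=0$ uses only the datum. It shows that the global solution of Proposition \ref{prop:V} takes the prescribed initial value.
\end{proof}

By \eqref{YPhi}, the matrix $Y(I-c_l\ee^{2\ii\theta}E_{21})$ is holomorphic at each $z_l$.

\section{Nonlinear steepest descent analysis}\label{sec:nsd}

Let $u$ be any Schwartz solution and let $v=x/t\in\cV$. We construct a matrix $Z$ with the same singularities as $Y$, such that $YZ^{-1}$ solves Riemann--Hilbert problem \ref{rhp} with a small form $\mu$. The signs of the exponents are governed by
\[
\theta=t\vartheta,\qquad \Im\vartheta=(v-\sv)\Im k,\qquad \Sigma_\pm=\{s\in\Sigma':\pm(v-\sv(s))>0\}.
\]

The zeros of $a$ in $\cR$ form a compact set which contains no marked point. On $\partial\cR$ this set has measure zero, since $a$ is bounded, holomorphic and not identically zero. This proves the assertions about $\cV_{\rm sing}$ made in the introduction. Call a zero \emph{retained} if its velocity lies in $\cV$. There are finitely many retained zeros in $\cR$, because an accumulation point would be a spectral singularity with velocity in $\cV$. The other zeros form two compact sets, $\cZ_+$ where $\sv<\inf\cV$ and $\cZ_-$ where $\sv>\sup\cV$.

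\subsection{Global parametrix}
Formula \eqref{canon} is the canonical factorization of a bounded holomorphic function \cite{Gar81}, normalized by $a(\infty)=1$. The measure $\lambda$ has no mass on the limit set of $\cG$. Such mass would give a positive harmonic function on $\cR$ vanishing on $\partial\cR$. The function \eqref{aminus} has the following properties.
\begin{enumerate}
\item[(a)] $|a|\le|a_-|\le1$. The modulus $|a_-|$ is $\cG$-invariant, so $a_-\circ\gamma=a_-(\gamma\infty)a_-$. Since $\log|a|$ is flat at the marked points, $a_-$ is continuous there with modulus one, and $a_-(\infty)=1$.
\item[(b)] The function $a_-$ continues analytically across $\Sigma_+$, with modulus one, and has no zeros near $\cZ_+$. The same is true of $a/a_-$, $\Sigma_-$ and $\cZ_-$.
\item[(c)] Near a nondegenerate stationary point $s$, the measure $\lambda$ has the smooth density $\frac12\log(1+|r|^2)$. Therefore, with $|\mathsf a_s|=1$,
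\[
a_-(z)=\mathsf a_s\big(\varsigma(z-s)\big)^{\ii\varsigma\nu}\Big(1+O\big(|z-s|\log|z-s|^{-1}\big)\Big).
\]
\end{enumerate}
By (a), the data \eqref{hatdata} satisfy the conditions of Theorem \ref{thm:ist}. Their wave matrix $\hat Y$ is unitary on $\Sigma$. If $a_0$ is the Blaschke product of the retained zeros, then $\hat Y\operatorname{diag}(a_0,1)$ is bounded, holomorphic and unitary on $\Sigma$, so it is a contraction. Hence $\hat Y^{\pm1}$ is bounded away from the retained zeros, uniformly in $x$ and $t$.

Let $\kappa_0$ be a cutoff function on $\cR$ which vanishes near the retained zeros and equals $1$ outside small discs around them. Let $\kappa:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$ we open the lenses with
\begin{align}
\kappa_\pm&=\kappa_0\,\kappa\big(\pm(v-\sv)/\delta\big)&&\text{for part (1) of Theorem \ref{thm:asymp}},\label{cut1}\\
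\kappa_\pm&=\kappa_0\,\kappa\big(\pm\Im\vartheta/(\delta y^2)\big)&&\text{for part (2).}\label{cut2}
\end{align}
In both cases the product $\kappa_+\kappa_-$ vanishes, and $\kappa_\pm=1$ near $\cZ_\pm$. Define
\[
Z_{\rm out}=a_-^{-\sigma_3}\Big(I+\kappa_+\sr_+\ee^{2\ii\theta}E_{21}+\kappa_-a^2\sr_-\ee^{-2\ii\theta}E_{12}\Big).
\]
By \eqref{Y},
\begin{equation}\label{regular}
YZ_{\rm out}^{-1}=F_+a_-^{\sigma_3}\ \text{ where }\kappa_+=1,\qquad YZ_{\rm out}^{-1}=F_-(a_-/a)^{\sigma_3}\ \text{ where }\kappa_-=1 .
\end{equation}
By (b), this matrix is regular near $\cZ_\pm$. It is unitary on the parts of $\Sigma$ where $\kappa_\pm=1$. At a retained zero it satisfies the same pole condition as $\hat Y$, by \eqref{hatdata}. So a single transformation removes the jump, the spectral singularities and the poles with other velocities. We have $\db(YZ_{\rm out}^{-1})=-YZ_{\rm out}^{-1}\mu_{\rm out}$, where
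\begin{equation}\label{muout}
\mu_{\rm out}=a_-^2\ee^{2\ii\theta}\big(\kappa_+\sm_++\sr_+\db\kappa_+\big)E_{21}+\Big(\frac a{a_-}\Big)^2\ee^{-2\ii\theta}\big(\kappa_-\sm_-+\sr_-\db\kappa_-\big)E_{12}.
\end{equation}
The coefficients $a_-$ and $a/a_-$ have modulus at most one, and $\sr_\pm$ is bounded on the support of $\db\kappa_\pm$.

\subsection{Local parametrix}\label{sec:local}
In this subsection we are in the setting of part (2), and all estimates are uniform in $v\in\cV$. There are finitely many orbits of stationary points. They are nondegenerate and stay away from the marked points and from the zeros of $a$.

Near a stationary point $s$ introduce coordinates $w$ and $\xi=\sqrt t\,w$ by
\[
\theta-\theta(s)=\varsigma\,\xi^2/4,\qquad \xi'(s)=\sqrt{2t|\vartheta''(s)|}.
\]
Choose $y=\Im w$ on a small half-disc $\mathbb D_s$ of fixed radius in $w$. Then the functions \eqref{cut2} depend only on $\arg\xi$ in $\mathbb D_s$. Put
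\begin{gather*}
r_s=\mathsf a_s^2\,(2t|\vartheta''(s)|)^{-\ii\varsigma\nu}\,r(s)\,\ee^{2\ii\theta(s)},\\
\mu_s=r_s(\varsigma\xi)^{2\ii\varsigma\nu}\ee^{\ii\varsigma\xi^2/2}\,\db\kappa_+\,E_{21}+\frac{\bar r_s}{1+|r_s|^2}(\varsigma\xi)^{-2\ii\varsigma\nu}\ee^{-\ii\varsigma\xi^2/2}\,\db\kappa_-\,E_{12}.
\end{gather*}
Appendix \ref{app:pc} provides a bounded unimodular matrix $\Pi$, unitary for real $\xi\ne0$, such that
\begin{equation}\label{Pi}
\db\Pi=-\Pi\mu_s,\qquad \Pi=I+\frac{P_s}{\xi}+O(\xi^{-2}),\qquad P_s=\varsigma\sqrt\nu\begin{pmatrix}0&\ee^{\ii\varphi_s}\\-\ee^{-\ii\varphi_s}&0\end{pmatrix}.
\end{equation}

On the support of $\kappa_\pm$ we have $|\ee^{\pm2\ii\theta}|\le\ee^{-2\delta ty^2}$. Since $\sm_\pm$ is flat on $\Sigma$, the terms of \eqref{muout} containing $\sm_\pm$ are $O(y\,t^{-n})$ for every $n$. Outside the half-discs, $\sr_\pm\db\kappa_\pm$ is supported at a positive distance from $\partial\cR$. This is because $|\Im\vartheta|\ge cy$ near the rest of the boundary, and also in the cusps. So these terms are exponentially small there.

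In $\mathbb D_s$ we have $|\db\kappa_\pm|\le C/|w|$, and $y\ge c|w|$ on the support of $\db\kappa_\pm$. Also $a^2\sr_-=\bar r/(1+|r|^2)$ at $s$. Property (c) therefore gives
\begin{equation}\label{diff}
|\mu_{\rm out}-\mu_s|\le C\log(1/|w|)\,\ee^{-ct|w|^2}+O(t^{-n})\qquad\text{in }\mathbb D_s .
\end{equation}

Let $\eta(|w|)$ be a cutoff function supported in $\mathbb D_s$ and equal to $1$ near $s$. Put $\Pi_\eta=\Pi$ where $\eta=1$, and $\Pi_\eta=\exp(\eta\log\Pi)$ where $0<\eta<1$. This is well defined for large $t$. Put $\Pi_\eta=I$ outside the half-discs. Then $\Pi_\eta$ is unimodular, and unitary on $\Sigma$.

We carry out this construction at all stationary points in $\Sigma$. The coordinate $\xi$ is the same along an orbit, and $r_{\gamma s}=\hat\chi^{x,t}(\gamma)^{-2}r_s$. So $\gamma$ acts on $\Pi_\eta$ by conjugation with $\hat\chi^{x,t}(\gamma)^{\sigma_3}$.

\subsection{Small norm problem}
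Fix $2<p<\infty$ and a smooth metric on $\cR$, and let $d$ be the distance to $p_1$. Let $D$ be a compact fundamental domain for $\cG$ in $\Omega$ with $\infty$ in its interior. Let $\cK\subset\Omega$ be a compact neighborhood of $D$, of the marked points and of the points $\gamma_i\infty$. Put
\[
\|\mu\|=\|\mu/d\|_{L^p(\cR)},\qquad \|W\|_\cK=\sup_{z\in\cK}(1+|z|)|W(z)|,\qquad \cC\mu(z)=\frac1\pi\int_{\mathbb C}\frac{\mu(z')}{z-z'}\,dA(z'),
\]
where $\mu$ is extended by reflection.

\begin{proposition}\label{prop:small}
There are $\varepsilon_0,C>0$, independent of $\rho_0$, such that for $\|\mu\|\le\varepsilon_0$ Riemann--Hilbert problem \ref{rhp} has a solution, and
\[
\|F-I\|_\cK\le C\|\mu\|,\qquad \|F-I+\cC\mu\|_\cK\le C\|\mu\|^2 .
\]
\end{proposition}
\begin{proof}
First let $\mu$ be smooth and compactly supported in the interior of $\cR$. Let $(F_\tau,\rho_\tau)$ be the solution for $\tau\mu$, $0\le\tau\le1$. It is smooth in $\tau$ by Proposition \ref{prop:solve}.

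The matrix $W=\partial_\tau F_\tau F_\tau^{-1}$ is anti-Hermitian on $\Sigma$ and vanishes at $\infty$. It satisfies $\db W=-F_\tau\mu F_\tau^{-1}$, and $W\circ\gamma-\rho_\tau(\gamma)W\rho_\tau(\gamma)^{-1}$ is constant. The form $F_\tau\mu F_\tau^{-1}$ is a $\rho_\tau$-form. So Propositions \ref{prop:liouville} and \ref{prop:cauchy} give the variational formula
\begin{equation}\label{var}
\partial_\tau F_\tau=-\cC\big[F_\tau\mu F_\tau^{-1}\big]\,F_\tau .
\end{equation}

Let $e(\tau)=\|F_\tau-I\|_\cK$. The norm $|F_\tau|=|F_\tau^{-1}|$ is $\cG$-invariant, so it is at most $1+e(\tau)$ everywhere. As long as $e\le1$, formula \eqref{var} and Proposition \ref{prop:cauchy} give $e(\tau)\le C\tau\|\mu\|$. For small $\varepsilon_0$ this bound persists up to $\tau=1$, which is the first estimate.

Next, $\rho_\tau(\gamma_i)=F_\tau(\gamma_i\infty)\rho_0(\gamma_i)$. By unitarity, $|\rho_\tau(\gamma)-\rho_0(\gamma)|\le|\gamma|\,e(\tau)$. Hence on $\gamma D$
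\[
|F_\tau\mu F_\tau^{-1}-\mu|\le C(1+|\gamma|)\,e(\tau)\,|\mu| .
\]
Inserting this in \eqref{var} and using Proposition \ref{prop:cauchy} again gives the second estimate.

Approximate a general $\mu$ in the norm $\|\cdot\|$ by forms $\mu_n$ as above. The reflected solutions $F_n$ are uniformly bounded, and $\db F_n$ is bounded in $L^p_{\rm loc}(\Omega)$. So they are locally equicontinuous. A subsequence converges to a solution, and both estimates pass to the limit.
\end{proof}

Near degenerate stationary points we use the following estimate in place of a local parametrix.

\begin{proposition}\label{prop:stable}
Let $F:\HH\to SL_2(\mathbb C)$ be bounded and holomorphic, with $\cG$-invariant norm and $F(\ii\infty)=I$. Suppose $\varepsilon:=\int_{\partial\cR}\log|F|\,dk\le1$. Then $|F(\ii\tau)-I|\le C\varepsilon/\tau$ for $\tau\ge1$. For each finite point $p_*$ in the orbit of a marked point, $|F(p_*+\ii0)-I|\le C(p_*)\,\varepsilon$.
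\end{proposition}
\begin{proof}
Let $h=\log|F|\ge0$ on $\Sigma$, and let $\ell$ be its Poisson integral. By subharmonicity $|F^{\pm1}|\le\ee^\ell$. By Harnack's inequality $\ell(z')\le3\ell(z)$ when $|z'-z|\le\frac12\Im z$.

For a unit vector $e$, the function $z'\mapsto\langle F(z)^{-1}F(z')e,e\rangle$ equals $1$ at $z$, and its real part is at most $\ee^{4\ell(z)}$ on that disc. The Borel--Carath\'eodory inequality bounds its derivative at $z$. Since the norm is at most twice the numerical radius,
\[
|F^{-1}F'|(z)\le8\big(\ee^{4\ell(z)}-1\big)/\Im z .
\]

Unfolding the series for $k$ gives $\varepsilon=\sum_j\int_\RR h\,d\zeta_j$. Since $h$ is invariant, this bounds $\int h\,ds$ and $\int h\,(s-p_*)^{-2}ds$ by $C\varepsilon$. Consider the path which descends the imaginary axis to $\ii$, runs horizontally to $p_*+\ii$, and descends to $p_*$. On it $\ell(z)\le C\varepsilon\Im z/(1+|z|^2)$. Thus $|F^{-1}F'|\le C\varepsilon/(1+|z|^2)$ on the path, and integration proves both claims.
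\end{proof}

\section{Proof of Theorem \ref{thm:asymp}}\label{sec:proof}

Put $Z=\hat YZ_{\rm out}$ for part (1) and $Z=\hat Y\Pi_\eta Z_{\rm out}$ for part (2), and let $F=YZ^{-1}$. By \eqref{regular} and the pole conditions, $F$ is bounded, and it is continuous except at the stationary points. It satisfies
\[
F\circ\gamma=\rho(\gamma)F\hat\rho(\gamma)^{-1},\qquad F(\infty)=I,\qquad\db F=-F\mu,
\]
with a $\hat\rho$-form $\mu$ computed below. Near the marked points and outside the cusps we have $Z=\hat Ya_-^{-\sigma_3}$. So \eqref{recon} becomes
\begin{equation}\label{final}
q=\hat q+2\ii\lim_{z\to\ii\infty}zF_{12},\qquad S_j=F(p_j)\hat S_jF(p_j)^{-1},\qquad\rho(\gamma)=F(\gamma\infty)\hat\rho(\gamma).
\end{equation}

\subsection*{Part (1)}
Here $\mu=\hat Y\mu_{\rm out}\hat Y^{-1}$, with the cutoffs \eqref{cut1}. On the support of $\kappa_\pm$ we have $|\ee^{\pm2\ii\theta}|\le\ee^{-c\delta ty}$. At the marked points the derivatives of $\sv$ have at most power growth, and $\sr_\pm$ is flat. Hence $|\mu|\le C_\delta\,d\,\ee^{-c\delta ty}$, and $\|\mu\|\le C_\delta t^{-1/p}$, uniformly in $v\in\cV$.

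For large $t$, let $F_1$ be the solution given by Proposition \ref{prop:small}. Then $F_2=FF_1^{-1}$ is bounded and holomorphic, and $|F_2|=|F|$ on $\Sigma$. By \eqref{regular}, $|F|=1$ at boundary points with $|\sv-v|\ge2\delta$. At the other boundary points, \eqref{Y} and $|a_-|\ge|a|=(1+|r|^2)^{-1/2}$ give $|F|\le(1+|r|)^3$. Therefore
\[
\int_{\partial\cR}\log|F_2|\,dk\le\varepsilon(\delta):=3\sup_{v\in\cV}\int_{\partial\cR\cap\{|\sv-v|\le2\delta\}}|r|\,dk .
\]
The measure $|r|\,dk$ is finite on the part of $\partial\cR$ where $\sv$ is close to $\cV$. Its image under $\sv$ has no atoms, because $\sv|_{\partial\cR}$ has finite level sets. Hence $\varepsilon(\delta)\to0$ as $\delta\to0$.

Propositions \ref{prop:small} and \ref{prop:stable} and formula \eqref{final} bound the three differences in part (1) by $C\varepsilon(\delta)+C_\delta t^{-1/p}$. Let $t\to\infty$ and then $\delta\to0$.

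\subsection*{Part (2)}
Now $\delta$ is fixed, and $F$ is unitary on $\Sigma$ off the stationary points. We have
\[
\mu=\hat Y\big(\db\Pi_\eta\,\Pi_\eta^{-1}+\Pi_\eta\mu_{\rm out}\Pi_\eta^{-1}\big)\hat Y^{-1}.
\]
Where $\eta=1$, the expression in parentheses equals $\Pi(\mu_{\rm out}-\mu_s)\Pi^{-1}$, which is estimated by \eqref{diff}. Where $0<\eta<1$, it equals $\db\eta\,P_s/\xi+O(t^{-1})$ by \eqref{Pi}. Outside the half-discs it is $O(y\,t^{-n})$. Thus
\[
\mu=\mu_1+\mu_2+\mu_3,\qquad \mu_1=\sum_s\db\eta\;\frac{\hat YP_s\hat Y^{-1}}{\xi}.
\]
Here $\mu_2$ is supported in the half-discs, and
\[
\|\mu_1\|=O(t^{-1/2}),\quad\|\mu_2\|=O(t^{-1/p}\log t),\quad\|\mu_2\|_{L^1(\cR)}=O(t^{-1}\log t),\quad\|\mu_3\|=O(t^{-1}).
\]
By the uniqueness in Proposition \ref{prop:solve}, $F$ is the solution of Proposition \ref{prop:small}. So
\[
\|F-I+\cC\mu\|_\cK=O(t^{-2/p}\log^2t).
\]
On the part of $\cK$ at a positive distance from the discs, the $L^1$ bound and \eqref{burnside} give $(1+|z|)|\cC\mu_2|=O(t^{-1}\log t)$. Also $\|\cC\mu_3\|_\cK=O(t^{-1})$.

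It remains to compute $\cC\mu_1$. Since $\hat Y$ is unitary on $\Sigma$, the function $f_s=\hat YP_s\hat Y^{-1}/\xi$ continues by reflection to the full disc around $s$. Its only singularity there is a simple pole at $s$, with residue $\mathsf A_s$. The reflected form $\mu_1$ equals $f_s\,\db\eta$ in that disc. Outside the disc, the Cauchy--Pompeiu formula gives $\cC[f_s\db\eta]=-\mathsf A_s/(z-s)$.

The sum over $s$ converges absolutely by \eqref{burnside}, because $|\vartheta''(\gamma s)|^{-1/2}=\gamma'(s)|\vartheta''(s)|^{-1/2}$. Choosing $p$ close to $2$, we obtain
\[
F(z)=I+\sum_s\frac{\mathsf A_s}{z-s}+O\Big(\frac{t^{-1+\varepsilon}}{1+|z|}\Big)
\]
near the marked points and the points $\gamma_i\infty$. Substitution in \eqref{final} completes the proof.\qed

\appendix

\section{Poincar\'e series and the Cauchy transform}\label{app:series}

The limit set of $\cG$ has length zero, and the exponent of convergence of $\cG$ is less than one \cite{Bea71}. As for every Schottky group, the spherical derivatives $|\gamma'|$ decay exponentially in $|\gamma|$ on compact subsets of $\Omega$. Hence, locally uniformly in $\Omega$,
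\begin{equation}\label{burnside}
\sum_{\gamma\in\cG}(1+|\gamma|)^n\,|\gamma'(z)|<\infty\qquad\text{for every }n.
\end{equation}
For unitary $\rho$, the terms of \eqref{series} are $O(|\gamma'|)$, so the series converges. Reindexing shows that its sum belongs to $\cL_\rho$. It has the prescribed polar parts and constant term. The next statement shows that it is the only such element.

\begin{proposition}\label{prop:liouville}
Let $W$ be holomorphic in $\HH$, continuous up to $\Sigma$ and anti-Hermitian on $\Sigma$. Suppose $W\circ\gamma-\rho(\gamma)W\rho(\gamma)^{-1}$ is constant for each $\gamma$, with $\rho$ unitary. Then $W$ is constant.
\end{proposition}
\begin{proof}
Evaluation on $\Sigma$ shows that the constants are anti-Hermitian. So $|W+W^*|$ is $\cG$-invariant, and hence bounded. The harmonic matrix $W+W^*$ vanishes on $\Sigma$, so it is zero. A holomorphic anti-Hermitian matrix is constant.
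\end{proof}

\begin{proposition}\label{prop:cauchy}
Let $\mu$ be a $\rho$-form with $\|\mu\|<\infty$. Then $\cC\mu$ is continuous in $\Omega$, anti-Hermitian on $\Sigma$ and zero at $\infty$. It satisfies $\db\cC\mu=\mu$, and $\cC\mu\circ\gamma-\rho(\gamma)\,\cC\mu\,\rho(\gamma)^{-1}$ is constant. If $\mu'$ is any measurable matrix function with $|\mu'|\le(1+|\gamma|)|\mu|$ on each $\gamma D$, then $\|\cC\mu'\|_\cK\le C\|\mu\|$, with $C$ independent of $\rho$.
\end{proposition}
\begin{proof}
Only finitely many tiles $\gamma D$ meet a neighborhood of $\cK$. For the others, a change of variables gives $\int_{\gamma D}|\mu|\,dA\le C\|\mu\|\sup_D|\gamma'|$. Moreover $|z-z'|\ge c(1+|z|)$ for $z\in\cK$ and $z'$ in these tiles. By \eqref{burnside} their total contribution obeys the stated bound.

For the nearby tiles use H\"older's inequality and $p>2$. In the coordinate $w=1/z$ at infinity, the kernel becomes $w/(w'(w-w'))$. The factor $1/w'$ is absorbed by the weight $1/d$, and the factor $w$ gives the decay. This proves the estimate and the continuity.

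The reality follows from $\mu(\bar z)=-\mu(z)^*$. The transformation law follows from the M\"obius invariance of the form $\big(\frac1{z_1-z'}-\frac1{z_2-z'}\big)dz'$.
\end{proof}

\section{Parabolic cylinder parametrix}\label{app:pc}

We use the solution of the standard model problem \cite{Its81,DZ93}, in its focusing form \cite{BJM18}. Let $r\in\mathbb C$ and $\nu=\frac1{2\pi}\log(1+|r|^2)$. For functions $\kappa_\pm$ of $\arg\xi\in[0,\pi]$ put
\[
T=I+\kappa_+r\ee^{\ii\xi^2/2}E_{21}+\kappa_-\frac{\bar r}{1+|r|^2}\ee^{-\ii\xi^2/2}E_{12}.
\]
There is an entire unimodular matrix $\mathbf P(\xi)$, built from parabolic cylinder functions, with the following properties. On the real line
\[
\mathbf P^*\mathbf P=\begin{pmatrix}1+|r|^2&\bar r\ee^{-\ii\xi^2/2}\\ r\ee^{\ii\xi^2/2}&1\end{pmatrix}.
\]
If $\kappa_+$ and $\kappa_-$ are the indicator functions of $[0,\frac\pi4]$ and $[\frac{3\pi}4,\pi]$, then $\Pi=\mathbf PT^{-1}\xi^{\ii\nu\sigma_3}$ is bounded in the upper half-plane, and
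\[
\Pi=I+\frac1\xi\begin{pmatrix}0&m\\-\bar m&0\end{pmatrix}+O(\xi^{-2}),\qquad m=\sqrt\nu\,\ee^{-\ii(\arg r+\pi/4+\arg\Gamma(\ii\nu))}.
\]
The bounds are uniform for $r$ in compact sets. For $r=0$ one has $\Pi=I$.

Now replace the indicator functions by the smooth angular cutoffs of section \ref{sec:local}. They differ from the indicators only on closed subsectors of the open quadrants. So $\Pi$ changes by a factor $I+O(\ee^{-c|\xi|^2})$, and the expansion is unchanged. On the real line $\xi^{-\ii\nu\sigma_3}T$ has the same Gram matrix as $\mathbf P$, so $\Pi$ is unitary there. Differentiation gives $\db\Pi=-\Pi\mu_s$ for $r=r_s$. This proves \eqref{Pi} for $\varsigma=1$. For $\varsigma=-1$ use the matrix $\overline{\Pi(-\bar\xi)}$, built with $r=\bar r_s$.

\begin{thebibliography}{DMM19}
\bibitem[AB60]{AB60} L. Ahlfors, L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960), 385--404.
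\bibitem[Bea71]{Bea71} A. F. Beardon, \emph{Inequalities for certain Fuchsian groups}, Acta Math. 127 (1971), 221--258.
\bibitem[Ber88]{Ber88} D. Bernard, \emph{On the Wess--Zumino--Witten models on Riemann surfaces}, Nuclear Phys. B 309 (1988), 145--174.
\bibitem[Ber22]{Ber22} M. Bertola, \emph{Nonlinear steepest descent approach to orthogonality on elliptic curves}, J. Approx. Theory 276 (2022), 105717.
\bibitem[BI88]{BI88} R. F. Bikbaev, A. R. Its, \emph{Asymptotics at $t\to\infty$ of the solution to the Cauchy problem for the Landau--Lifshitz equation}, Theoret. and Math. Phys. 76 (1988), 665--675.
\bibitem[BJM18]{BJM18} M. Borghese, R. Jenkins, K. T.-R. McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e C 35 (2018), 887--920.
\bibitem[CY19]{CY19} K. Costello, M. Yamazaki, \emph{Gauge theory and integrability, III}, arXiv:1908.02289.
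\bibitem[DZ93]{DZ93} P. Deift, X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. 137 (1993), 295--368.
\bibitem[DIP24]{DIP24} H. Desiraju, A. Its, A. Prokhorov, \emph{Nonlinear steepest descent on a torus: a case study of the Landau--Lifshitz equation}, arXiv:2405.17662.
\bibitem[DMM19]{DMM19} M. Dieng, K. T.-R. McLaughlin, P. D. Miller, \emph{Dispersive asymptotics for linear and integrable equations by the $\bar\partial$ steepest descent method}, arXiv:1809.01222.
\bibitem[Don92]{Don92} S. K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. 8 (1992), 89--122.
\bibitem[Gar81]{Gar81} J. B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.
\bibitem[Its81]{Its81} A. R. Its, \emph{Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations}, Soviet Math. Dokl. 24 (1981), 452--456.
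\bibitem[KT12]{KT12} S. Kamvissis, G. Teschl, \emph{Long-time asymptotics of the periodic Toda lattice under short-range perturbations}, J. Math. Phys. 53 (2012), 073706.
\bibitem[Kri02]{Kri02} I. Krichever, \emph{Vector bundles and Lax equations on algebraic curves}, Comm. Math. Phys. 229 (2002), 229--269.
\bibitem[KN80]{KN80} I. M. Krichever, S. P. Novikov, \emph{Holomorphic bundles over algebraic curves and non-linear equations}, Russian Math. Surveys 35:6 (1980), 53--79.
\bibitem[LOZ03]{LOZ03} A. M. Levin, M. A. Olshanetsky, A. Zotov, \emph{Hitchin systems -- symplectic Hecke correspondence and two-dimensional version}, Comm. Math. Phys. 236 (2003), 93--133.
\bibitem[Mik82]{Mik82} A. V. Mikhailov, \emph{The Landau--Lifschitz equation and the Riemann boundary problem on a torus}, Phys. Lett. A 92 (1982), 51--55.
\bibitem[Rod84]{Rod84} Yu. L. Rodin, \emph{The Riemann boundary problem on Riemann surfaces and the inverse scattering problem for the Landau--Lifschitz equation}, Physica D 11 (1984), 90--108.
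\bibitem[Skl79]{Skl79} E. K. Sklyanin, \emph{On complete integrability of the Landau--Lifshitz equation}, LOMI preprint E-3-79, 1979.
\bibitem[ZM83]{ZM83} V. E. Zakharov, A. V. Mikhailov, \emph{Method of the inverse scattering problem with spectral parameter on an algebraic curve}, Funct. Anal. Appl. 17 (1983), 247--251.
\bibitem[Zho89]{Zho89} X. Zhou, \emph{Direct and inverse scattering transforms with arbitrary spectral singularities}, Comm. Pure Appl. Math. 42 (1989), 895--938.
\end{thebibliography}

\end{document}
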